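\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{dfn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\mC}{\mathbb{C}}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\mT}{\mathbb{T}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\ba}{{\bf a}}
\newcommand{\bb}{{\bf b}}
\newcommand{\bc}{{\bf c}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\DD}{{\cal D}}
\newcommand{\EE}{{\cal E}}
\newcommand{\HH}{{\cal H}}
\newcommand{\PP}{{\cal P}}
\newcommand{\TT}{{\cal T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\thet}{\vartheta}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand\qed{\hfill\rule{1ex}{1ex}\par\medskip}

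\begin{document}

\title{Convex billiards that rotate rigidly\\ on most of the phase space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{sec:intro}

Let $D$ be a bounded convex domain in $\mR^{n+1}$, $n\ge1$. We call $D$ a {\it table} if $\partial D$ is a $C^\infty$ hypersurface with positive principal curvatures and $D$ is preserved by the reflections in all coordinate hyperplanes. The phase space $\PP$ of the billiard in $D$ is the set of chords, that is, of ordered pairs of distinct points of $\partial D$. The billiard map $\beta$ sends $(\ba,\bb)$ to the chord $(\bb,\bc)$ for which $\bb$ is a critical point of $|\ba-\bb|+|\bb-\bc|$ on $\partial D$. It preserves the symplectic volume $\meas$, and
\begin{equation}
\label{measP}
  \meas\PP=\omega_n|\partial D|,
\end{equation}
where $\omega_n$ is the volume of the unit ball in $\mR^n$ and $|\partial D|$ is the area of the boundary.

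Let $I$ be the reflection in the horizontal hyperplane $\{x_{n+1}=0\}$. It acts on $\PP$ and commutes with $\beta$. The vertical axis carries an orbit $\gamma$ of period two. We compare $I\circ\beta$ with the rotations $\rho_\theta$, $\theta\in\mT^n=\mR^n/2\pi\mZ^n$, of the space $\mR^{2n}=\{(a,b)\}$:
$$
  \rho_\theta:\ (a_j,b_j)\mapsto
  (a_j\cos\theta_j+b_j\sin\theta_j,\ -a_j\sin\theta_j+b_j\cos\theta_j).
$$
They preserve the polydiscs $\Delta_r=\{a_j^2+b_j^2<r^2,\ j=1,\ldots,n\}$. A vector $\alpha$ is nonresonant if $e^{ik\cdot\alpha}\ne1$ for all $k\in\mZ^n\setminus\{0\}$. It is Diophantine if, moreover, $|e^{ik\cdot\alpha}-1|\ge c|k|^{-\sigma}$ for some $c,\sigma>0$.

\begin{dfn}
An isochronous island with a nonresonant frequency vector $\alpha$ is an open set $\DD=\DD_+\cup I\DD_+\subset\PP$ such that the chords of $\DD_+$ go from the upper half of $\partial D$ to the lower half, and some diffeomorphism $\Delta_r\to\DD_+$ sends the origin to the vertical chord and conjugates $\rho_\alpha$ to $I\circ\beta$.
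\end{dfn}

All motions in such an island are quasi-periodic with the same frequencies, and $\gamma$ is its only periodic orbit.

The search for isochronous islands was started by Treschev, in \cite{T13,T15} for $n=1$ and in \cite{T17} for all $n$. He proved that for each nonresonant $\alpha$ there is an even formal series $f$ such that the billiard between the graphs of $\pm f$ is formally conjugate to $\rho_\alpha$, and he conjectured convergence for Diophantine $\alpha$. For $n=1$ the underlying triangular system of equations goes back to \cite{CdV}; see also \cite{ST}. Wang and Zhang \cite{WZ} showed that for $n=1$ and Diophantine $\alpha$ the series is of Gevrey class. Koval \cite{Kov} proved generic divergence in the wider problem where odd terms and a nonlinear normal form are prescribed. These papers deal with formal series and do not produce an island. On the other hand, the rigidity theorems related to the Birkhoff conjecture, such as \cite{KS,BM,OAI}, concern non-contractible invariant curves and do not forbid islands.

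Convergence is a property of a germ, and by itself it says nothing about the size of the island. The following global question is raised in \cite{T17}.
\medskip

{\bf Q}. Which values can the ratio $\meas\DD/\meas\PP$ take?
\medskip

The computations reported there for $n=1$ give values above $1/2$. We answer the question completely, in every dimension.

\begin{theo}
\label{theo:main}
For any $n\ge1$ and any $\thet\in(0,1)$ there is a table $D\subset\mR^{n+1}$ with an isochronous island $\DD$ such that
$$
  \meas\DD=\thet\,\meas\PP .
$$
The frequency vector is Diophantine. The conjugacy and the part of $\partial D$ visited by the orbits of $\DD$ are real-analytic.
\end{theo}

\begin{cor}
In every dimension there are smooth convex billiards with positively curved boundary for which the closure of the set of periodic points occupies an arbitrarily small fraction of the phase space.
\end{cor}

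The value $1$ is impossible. Indeed, every chord of an island crosses the horizontal section of $D$, so by the Crofton formula
$$
  \frac{\meas\DD}{\meas\PP}\le\frac{2\,|D\cap\{x_{n+1}=0\}|}{|\partial D|}<1 .
$$
This inequality also shows that a ratio close to $1$ requires a very flat table.

Here is the idea of the construction. In a channel $|x_2|<h(\eps x_1)$ the product of $h$ and the sine of the angle between the velocity and the axis is an adiabatic invariant, see for example \cite{AKN}. This product is the Clairaut integral of the metric $dx^2+h^2(x)\,dt^2$, and the number of impacts is proportional to the longitude $t$. For $h=\cos x$ the metric is the round one. Its geodesics $\tan x=A\cos(t-t_0)$ have the same period in $t$ for all amplitudes $A$. Thus the lens $|x_2|<\cos(\eps x_1)$ is approximately isochronous on nearly all of its phase space. In higher dimensions we repeat the operation: from a table $\hat D$ we form the long body whose cross-sections are $\cos x\cdot\hat D$.

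The main work is to correct the boundary so that the approximate conjugacy becomes exact on a prescribed large region. The same tool applies near the circle, where it explains other observations of \cite{T17}.
\medskip

{\bf The case $n=1$, $\alpha$ close to $\pi$}. Let $f=\sum f_{2j}x^{2j}$ be Treschev's series with $f(0)=-1/2$. On numerical grounds it is conjectured in \cite{T17}, for Diophantine $\alpha/2\pi\in(0.3,0.5)$, that $f_{2j}$ behaves like a geometric progression times $j^{-3/2}$, and that the graph of $f$ continues analytically through two points with vertical tangents. Put
$$
  \EE=\{\eps>0:\ |e^{ik\eps}-1|\ge\eps/(2k^2)\ \mbox{ for all } k\ge1\}.
$$
Only the indices $k>\pi/t$ exclude points of $(0,t)$, and each of them excludes a set of measure $O(t^2k^{-2})$. Hence $\EE$ has density one at zero.

\begin{theo}
\label{theo:circle}
Let $\alpha=\pi-\eps$, where $\eps\in\EE$ is sufficiently small.

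(1) The series $f$ converges. Its graph is a part of the curve
$$
  v\mapsto\tfrac12\varrho(v)(\sin v,-\cos v),\qquad
  \varrho(v)=1+\eps^2v^2/8+O(\eps^4),
$$
where $\varrho$ is even and holomorphic in the disc $|v|<5$.

(2) The radius of convergence is $x_*=\frac12+\frac{\pi^2}{64}\eps^2+O(\eps^4)$. The curve has vertical tangents at $x=\pm x_*$, and for some $c_0\ne0$
$$
  f_{2j}=\frac{c_0}{x_*^{2j}j^{3/2}}\Big(1+O\Big(\frac1j\Big)\Big),\qquad
  \frac{f_{2j}}{f_{2j-2}}=\frac1{x_*^2}\Big(1-\frac3{2j}+O\Big(\frac1{j^2}\Big)\Big).
$$

(3) The graph of $f$ does not lie on any embedded closed real-analytic curve.
\end{theo}

We do not address the other frequencies in the interval above, nor the questions of \cite{T17} on Whitney smoothness and on the Laplace spectrum.

The paper is organized as follows. In Section \ref{sec:conj} we reduce the conjugacy problem to one scalar equation. In Section \ref{sec:abel} we invert the operator which determines the correction of the boundary. In Section \ref{sec:exact} we show that an approximate solution with an error $O(\eps^2)$ is close to an exact one. Theorem \ref{theo:main} is proved in Section \ref{sec:susp} and Theorem \ref{theo:circle} in Section \ref{sec:circle}.

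Two ingredients come from earlier work. The role of the averaged length is shown in \cite{T17}. The splitting of a Newton step into a correction of the boundary and a correction of the conjugacy is used in \cite{WZ}; the second half is in the spirit of R\"ussmann's theorem \cite{Rus}. In \cite{WZ} the first half is unbounded in the norms used, which leads to Gevrey estimates only. Lemma \ref{lem:abel} removes this obstacle, on complex neighborhoods of arbitrarily large real balls.

\section{Conjugacy equation}
\label{sec:conj}

\subsection{Domains and averaging}

Fix $M\ge1$ and $R\ge1$. We put
$$
  q(t)=(\re t)^2+M^2(\im t)^2,\quad t\in\mC,\qquad
  \|v\|^2=\sum q(v_j),\quad v\in\mC^n,
$$
and for $s\le R$
$$
  B_s=\{v\in\mC^n:\|v\|<s\},\qquad
  U_s=\{\zeta=(a,b)\in\mC^{2n}:\|a\|^2+\|b\|^2<s^2\}.
$$
These are convex neighborhoods of the real balls of radius $s$. We write $|\cdot|$ for the usual Hermitian norm and $|\cdot|_s$ for the supremum norm on $B_s$ or $U_s$. Unless stated otherwise, functions on these domains are holomorphic and real at real points.

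The domain $U_s$ is preserved by the rotations $\rho_\theta$, $\theta\in\mT^n$, and by the involution $\tau(a,b)=(a,-b)$. We have $\tau\circ\rho_\theta=\rho_{-\theta}\circ\tau$. The $j$-th {\it sign change} is the map $v_j\mapsto-v_j$ of $\mC^n$, or the map $(a_j,b_j)\mapsto(-a_j,-b_j)$ of $\mC^{2n}$. A function is {\it even} if all sign changes preserve it. A map with values in $\mC^n$ is {\it odd} if it commutes with all sign changes. A function or a form is {\it invariant} if all $\rho_\theta$ preserve it. For a given $\alpha$ we put
$$
  \langle h\rangle=\frac1{(2\pi)^n}\int_{\mT^n}\rho_\theta^*h\,d\theta,\qquad
  h^\pm=h\circ\rho_{\pm\alpha}.
$$

\begin{lem}
\label{lem:basic}
(1) Restriction to $\{b=0\}$ is a bijection between invariant functions on $U_s$ and even functions on $B_s$, and it preserves $|\cdot|_s$. Invariant functions satisfy $h\circ\tau=h$.

(2) Suppose that $|e^{ik\cdot\alpha}-1|\ge\varkappa|k|^{-\sigma}$ for all $k\ne0$, and that $\langle H\rangle=0$. Then the equation $u^+-u=H$ has a unique solution with $\langle u\rangle=0$, and
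$$
  |u|_{s-\delta}\le C\varkappa^{-1}\delta^{-\sigma-n}|H|_s,\qquad C=C(n,M,R,\sigma).
$$
If $H$ is even and $H\circ\tau=H^-$, then $u$ is even and $u\circ\tau=-u$.
\end{lem}

{\it Proof}. (1) We have $q(t)=\tilde q(t^2)$, where the function
$$
  \tilde q(z)=\tfrac12(M^2+1)|z|-\tfrac12(M^2-1)\re z
$$
is subadditive. An even function on $B_s$ has the form $\tilde h(v_1^2,\ldots,v_n^2)$ with $\tilde h$ holomorphic on $\{\sum\tilde q(z_j)<s^2\}$. By subadditivity $\tilde h(a_1^2+b_1^2,\ldots,a_n^2+b_n^2)$ is defined on $U_s$. This is the only invariant extension, because every real orbit of the torus meets $\{b=0\}$.

(2) Expand $H=\sum_{k\ne0}H_k$, where $H_k\circ\rho_\theta=e^{ik\cdot\theta}H_k$. Since $\rho_\theta U_{s-\delta}\subset U_s$ for complex $\theta$ with $|\im\theta|\le c\delta$, we have $|H_k|_{s-\delta}\le e^{-c\delta|k|}|H|_s$. The solution is $u=\sum H_k/(e^{ik\cdot\alpha}-1)$. If $H\circ\tau=H^-$, then $-u\circ\tau$ solves the same equation, so it equals $u$. Evenness and reality follow from uniqueness in the same way. \qed

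\subsection{Frames}

Let $E=\operatorname{diag}(1,\ldots,1,\eps)$, where $0<\eps\le1$. For small $\eps$ the last coordinate will be slow.

\begin{dfn}
A frame on $U_s$ is a pair of odd maps $\chi,p:U_s\to\mC^n$ such that $\chi\circ\tau=\chi$, $p\circ\tau=-p$, and the form $d\mu$ is invariant, where
$$
  \mu=p\cdot E^{-1}d\chi .
$$
A frame is normalized if $\chi(a,0)=a$.
\end{dfn}

The form $\mu-\langle\mu\rangle$ is closed. Hence it equals $dS$, where $S(0)=0$. We call $S$ the {\it primitive} of the frame. It is even and is characterized by the conditions
\begin{equation}
\label{prim}
  \mu-dS\ \mbox{ is invariant},\qquad S\circ\tau=-S .
\end{equation}
Indeed, the difference of two such functions is invariant and changes sign under $\tau$, so it vanishes by Lemma \ref{lem:basic}.

\subsection{Main equation}

Let $L(v,v')$ be a Lagrangian which is symmetric in $v,v'$ and is preserved by simultaneous sign changes of $v$ and $v'$. Given a constant $\ell_0$, we define the {\it defect} of a frame by
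$$
  G=L(\chi,\chi^+)-\ell_0-S^++S .
$$
It is even, and $G\circ\tau=G^-$. By (\ref{prim})
\begin{equation}
\label{dG}
\begin{gathered}
  dG=\xi_1\cdot d\chi+\xi_2\cdot d\chi^+,\\
  \xi_1=\partial_1L(\chi,\chi^+)+E^{-1}p,\qquad
  \xi_2=\partial_2L(\chi,\chi^+)-E^{-1}p^+ .
\end{gathered}
\end{equation}
Our main equation is $G=0$. If it holds and the Jacobian of $(\chi,\chi^+)$ does not vanish, then $\xi_1=\xi_2=0$, that is,
\begin{equation}
\label{EL}
  E^{-1}p=-\partial_1L(\chi,\chi^+)=\partial_2L(\chi^-,\chi).
\end{equation}
So for every $\zeta$ the sequence $\chi(\rho_{k\alpha}\zeta)$, $k\in\mZ$, is a trajectory of the discrete Lagrangian system.

\section{Abel equation}
\label{sec:abel}

The average of the defect has to be removed by a change of the boundary. This leads to a perturbation of Abel's integral equation.

\begin{lem}
\label{lem:abel}
There are $\eta,C>0$, depending only on $n,M,R$, with the following property. Suppose that $1\le s\le R$ and that $\chi:U_s\to\mC^n$ and $w:U_s\to\mC$ satisfy
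\begin{equation}
\label{close}
  |\chi(a,b)-a|\le2\eta|b|^2,\qquad |w-1|\le2\eta .
\end{equation}
Then $\chi(U_{s'})\subset B_{s'}$ for all $s'\le s$. For any bounded invariant function $h$ on $U_s$ there is an even function $g$ on $B_s$ such that
$$
  \langle w\,g\circ\chi\rangle=h,\qquad
  |g|_{s-\delta}\le C\delta^{-2n}|h|_s\quad(0<\delta<s).
$$
\end{lem}

{\it Proof}. In this proof functions need not be real. Choose $\eta_0\in(0,1]$ so small that the inequality $|\chi-a|\le\eta_0|b|^2$ implies
\begin{equation}
\label{inside}
  \|\chi(a,b)\|^2\le\|a\|^2+\tfrac12\|b\|^2 .
\end{equation}
This gives the first assertion if $2\eta\le\eta_0$. For $v\in B_s$ put
$$
  q_j=q(v_j),\qquad d=s^2-\|v\|^2,\qquad \Pi=\prod_j(1+q_j/d).
$$
For $k=0,1,2$ let $\HH_k$ be the Banach space of even holomorphic functions on $B_s$ with the norm $\sup d^{2n}\Pi^{k/2}|g|$. The mean value of $(1+c\sin^2\theta)^{-1}$ is $(1+c)^{-1/2}$, and $(1+\sum x_j)^l\ge\prod(1+x_j)$ for $x_j\ge0$, $l\ge n$. Therefore
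\begin{equation}
\label{integral}
  \int_{\mT^n}\Big(d+\frac12\sum q_j\sin^2\theta_j\Big)^{-l}d\theta
  \le Cd^{-l}\Pi^{-1/2},\qquad l\ge n .
\end{equation}
Below, products of vectors such as $v\cos\theta$ are taken componentwise. We estimate three operators, with constants depending only on $n,M,R$.
\medskip

{\bf (a)} Let $|\chi-a|\le\eta_0|b|^2$ and $|w|\le2$. Put $\cA g=\langle w\,g\circ\chi\rangle|_{b=0}$. By (\ref{inside}) the value of $d$ at the point $\chi(v\cos\theta,-v\sin\theta)$ is at least $d+\frac12\sum q_j\sin^2\theta_j$. So (\ref{integral}) with $l=2n$ shows that $\cA:\HH_0\to\HH_1$ is bounded.
\medskip

{\bf (b)} Put
$$
  \cB g(v)=\int_{[0,\pi/2]^n}g(v\cos\theta)\prod_j\cos\theta_j\,d\theta .
$$
Denote by primes the values at the point $v\cos\theta$. Then $d'=d+\sum q_j\sin^2\theta_j$ and $d'+q_j'\ge d+q_j$. Hence
$$
  (d')^{-2n}(\Pi')^{-1/2}=(d')^{-3n/2}\prod(d'+q'_j)^{-1/2}
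  \le(d')^{-3n/2}d^{-n/2}\Pi^{-1/2}.
$$
By (\ref{integral}) with $l=3n/2$, the operator $\cB:\HH_1\to\HH_2$ is bounded.
\medskip

{\bf (c)} Put
$$
  \TT g(v)=\partial_{t_1}\ldots\partial_{t_n}\big(t_1\ldots t_n\,g(tv)\big)\big|_{t=(1,\ldots,1)} .
$$
On the polydisc $|t_j-1|\le cd/(d+q_j)$, where $c=1/(12Mn)$, we have
$$
  |q(t_jv_j)-q_j|\le3M|t_j-1|q_j\le d/(4n).
$$
So $tv\in B_s$, and the weight $d^{2n}\Pi=d^n\prod(d+q_j)$ at $tv$ is at least $(3/4)^{2n}$ times its value at $v$. The Cauchy estimate on this polydisc loses the factor $c^{-n}\Pi$. Thus $\TT:\HH_2\to\HH_0$ is bounded.
\medskip

Let $\cA_z$ correspond to the pair $a+z(\chi-a)$, $1+z(w-1)$. On the monomial $v^{2k}$ the operators $\cA_0$, $\cB$, $\TT$ act as multiplication by
$$
  \prod_j\frac{(2k_j-1)!!}{(2k_j)!!},\qquad
  \prod_j\frac{(2k_j)!!}{(2k_j+1)!!},\qquad
  \prod_j(2k_j+1).
$$
Comparing Taylor series at zero, we see that $\TT\cB$ is injective and $\TT\cB\cA_0=\id$.

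By (\ref{close}) and {\bf (a)}--{\bf (c)}, the operators $\TT\cB\cA_z$ are uniformly bounded on $\HH_0$ for complex $|z|\le\eta_0/(2\eta)$. For fixed $g$ and $v$ the value $\TT\cB\cA_zg(v)$ is holomorphic in $z$. The Schwarz lemma gives $\|\TT\cB\cA_1-\id\|\le C\eta/\eta_0$, which is at most $1/2$ for small $\eta$. Then
$$
  g=(\TT\cB\cA_1)^{-1}\TT\cB\big(h|_{b=0}\big)
$$
satisfies $\cA_1g=h|_{b=0}$, and so it solves the equation by Lemma \ref{lem:basic}(1). The Neumann series shows that $g$ is real for real data. Finally, the weight $d^{2n}\Pi^{1/2}$ is bounded, so $\|g\|_{\HH_0}\le C|h|_s$, and $d\ge\delta$ on $B_{s-\delta}$. \qed

\section{Exact solution}
\label{sec:exact}

Fix $1\le s_0<s_1\le R$. Let $\eps$ range over a set of positive numbers accumulating at zero. Suppose that for each $\eps$ we are given a vector $\alpha$, a real constant $\ell_0$, a normalized frame $(\chi_0,p_0)$ on $U_{s_1}$, an invariant function $\nu$ on $U_{s_1}$, and a family of Lagrangians
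$$
  L_g(v,v')=\Lambda\big(v,\,E^{-1}(v'-v),\,g(v),\,g(v')\big),
$$
whose parameter $g$ is an even function. With a function $g$ and a frame we associate
$$
  y=E^{-1}(\chi^+-\chi),\qquad w=\nu\,(\Lambda_3+\Lambda_4^-).
$$
Here $\Lambda_3,\Lambda_4$ are the derivatives of $\Lambda$ in the last two arguments, evaluated at $(\chi,y,g\circ\chi,g\circ\chi^+)$. Let $y_0,w_0$ correspond to the initial frame and $g=0$. We make the following assumptions. All bounds in them, as well as $c,\sigma>0$, are independent of $\eps$.
\medskip

{\bf (1)}. The function $\Lambda$ is holomorphic, real and bounded on the $c$-neighborhood of the set $(\chi_0,y_0,0,0)(U_{s_1})$. It is preserved by simultaneous sign changes of the first two arguments, and $\Lambda(v,y,g,g')=\Lambda(v+Ey,-y,g',g)$ when both sides are defined.

{\bf (2)}. The functions $\chi_0,p_0,y_0,\nu$ are bounded in $C^2(U_{s_1})$. The Jacobi matrices of $(\chi_0,p_0)$ and $(\chi_0,y_0)$ have bounded inverses.

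{\bf (3)}. $|\chi_0-a|\le\eta|b|^2$ and $|w_0-1|\le\eta$, with $\eta$ from Lemma \ref{lem:abel}.

{\bf (4)}. $|e^{ik\cdot\alpha}-1|\ge c\eps|k|^{-\sigma}$ for all $k\ne0$.

{\bf (5)}. For $g=0$ the defect of the initial frame is $O(\eps^2)$ on $U_{s_1}$.

\begin{theo}
\label{theo:kam}
For all sufficiently small $\eps$ there are an even function $g=O(\eps^2)$ on $B_{s_0}$ and a normalized frame $(\chi,p)$ on $U_{s_0}$ whose defect with respect to $L_g$ vanishes. Moreover, $(\chi,p,y)-(\chi_0,p_0,y_0)=O(\eps)$ in $C^2(U_{s_0})$.
\end{theo}

We call $(g,\chi,p)$ an {\it admissible triple of radius} $s\in[s_0,s_1]$ if $g$ is even on $B_s$, $(\chi,p)$ is a normalized frame on $U_s$, and
$$
  |g|_s+\|(\chi,p,y)-(\chi_0,p_0,y_0)\|_{C^2(U_s)}\le\sqrt\eps .
$$
The difference $\chi-\chi_0$ vanishes for $b=0$ and is preserved by $\tau$. So by Taylor's formula
\begin{equation}
\label{taylor}
  |\chi-\chi_0|\le C\|\chi-\chi_0\|_{C^2(U_s)}|b|^2 .
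\end{equation}
Hence for small $\eps$ an admissible triple satisfies (\ref{close}), its defect is defined on $U_s$, and the Jacobi matrices of $(\chi,p)$ and $(\chi,y)$ have bounded inverses.

\begin{lem}
\label{lem:step}
There are constants $C,N$ such that the following holds for small $\eps$. Suppose that an admissible triple of radius $s$ has the defect $|G|_s\le e$, and that
$$
  0<\delta\le\min(1,s-s_0),\qquad C\delta^{-N}e\le\eps^{3/2}.
$$
Then there are an even function $g_*$ on $B_{s-\delta}$ and a normalized frame $(\chi_*,p_*)$ on $U_{s-\delta}$, with the defect $G_*$, such that
\begin{gather*}
  |g_*-g|_{s-\delta}\le C\delta^{-N}e,\qquad
  |G_*|_{s-\delta}\le C\delta^{-N}e^2/\eps,\\
  \|(\chi_*,p_*,y_*)-(\chi,p,y)\|_{C^2(U_{s-\delta})}\le C\delta^{-N}e/\eps .
\end{gather*}
\end{lem}

It is essential that the new defect is of order $e^2/\eps$. The direct estimate $(e/\eps)^2$ would be useless under assumption {\bf (5)}.
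\medskip

{\it Proof}. We write $x\lesssim x'$ if $x\le C'\delta^{-N'}x'$ with constants independent of $\eps,\delta,e$ and of the triple. We reduce the radius by $\delta/100$ at each Cauchy estimate, at each use of Lemmas \ref{lem:basic}(2) and \ref{lem:abel}, and at each composition with a map close to the identity. Fewer than a hundred reductions are needed. The constants $C,N$ are chosen last, so large that each quantity $\lesssim e/\eps$ below is at most $\delta\sqrt\eps$. Then all flows and compositions are defined.
\medskip

{\bf (a)} {\it The boundary}. By Lemma \ref{lem:abel} there is an even function $g_1$ such that
$$
  \langle w\,g_1\circ\chi\rangle=-\nu\langle G\rangle,\qquad |g_1|\lesssim e .
$$
Put $g_*=g+g_1$. The defect of the old frame with respect to $L_{g_*}$ is
$$
  \tilde G=G+\Lambda_3\,g_1\circ\chi+\Lambda_4\,g_1\circ\chi^++O(|g_1|^2).
$$
We have $\langle\Lambda_4\,g_1\circ\chi^+\rangle=\langle\Lambda_4^-g_1\circ\chi\rangle$, and $\nu\ne0$ by {\bf (3)}. Therefore $|\langle\tilde G\rangle|\lesssim e^2$. The function $H=\tilde G-\langle\tilde G\rangle$ is even and satisfies $H\circ\tau=H^-$ and $|H|,|dH|\lesssim e$.
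\medskip

{\bf (b)} {\it The frame}. Let $u^+-u=H$ as in Lemma \ref{lem:basic}(2). Then $|du|\lesssim e/\eps$. Write $du=u_\chi\cdot d\chi+u_p\cdot dp$ and define the Hamiltonian vector field $V$ by $\imath_Vd\mu=du$. In coordinates,
$$
  d\chi(V)=-Eu_p,\qquad dp(V)=Eu_\chi .
$$
Hence both $|V|$ and $|E^{-1}d\chi(V)|$ are $\lesssim e/\eps$. Sign changes preserve $u$ and $\mu$, while $\tau$ reverses the signs of both. So the flow $\phi_t$ of $V$, $|t|\le1$, commutes with the sign changes and with $\tau$. It also preserves $d\mu$ and $u$. Thus $(\chi_t,p_t)=(\chi,p)\circ\phi_t$ is a frame. Denoting $\partial_t$ by a dot, we have
\begin{equation}
\label{speed}
  |E^{-1}\dot\chi_t|,\ |\dot p_t|,\ |\dot y_t|\lesssim e/\eps .
\end{equation}
By Cauchy estimates the same holds in $C^2$. In particular, the Jacobi matrix of $(\chi_t,y_t)$ keeps a bounded inverse, and the defect $G_t$ of the frame $(\chi_t,p_t)$ with respect to $L_{g_*}$ is defined.

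By Cartan's formula $\partial_t\phi_t^*\mu=d\big(u+p_t\cdot E^{-1}\dot\chi_t\big)$. The function in brackets changes sign under $\tau$. So by (\ref{prim}) the primitives satisfy $\dot S_t=u+p_t\cdot E^{-1}\dot\chi_t$. In the notation of (\ref{dG}) this gives
$$
  \dot G_t=\xi_1\cdot\dot\chi_t+\xi_2\cdot\dot\chi_t^+-(u^+-u).
$$
Define the vector field $Y_t$ by $d\chi_t(Y_t)=\dot\chi_t$, $dy_t(Y_t)=\dot y_t$. Then $d\chi_t^+(Y_t)=\dot\chi_t^+$, and $|Y_t|\lesssim e/\eps$ by (\ref{speed}). Comparison with (\ref{dG}) yields the transport equation
$$
  \dot G_t=dG_t(Y_t)-H,\qquad G_t|_{t=0}=\langle\tilde G\rangle+H .
$$
Let $\zeta(t)$ be the solution of $\dot\zeta=-Y_t(\zeta)$ with a given endpoint $\zeta(1)$. Then
$$
  G_1(\zeta(1))=\langle\tilde G\rangle(\zeta(0))
  +\int_0^1\big(H(\zeta(0))-H(\zeta(t))\big)\,dt .
$$
Consequently $|G_1|\lesssim e^2/\eps$.
\medskip

{\bf (c)} {\it The normalization}. The flow $\phi_t$ preserves the set $\{b=0\}$ of fixed points of $\tau$ and commutes with the sign changes. Hence the $a_j$-component of $\phi_{-1}(a,0)$ is $a_j(1+\psi_j(a))$, where $\psi_j$ is even. Applying a Cauchy estimate to $\partial_{a_j}(a_j\psi_j)$ and integrating in $a_j$, we get $|\psi_j|\lesssim e/\eps$. Extend $\psi_j$ to invariant functions by Lemma \ref{lem:basic}(1) and define the map
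$$
  \Psi:\ (a_j,b_j)\mapsto\big(1+\psi_j(a,b)\big)(a_j,b_j).
$$
It commutes with $\tau$ and with all $\rho_\theta$, and $\Psi(a,0)=\phi_{-1}(a,0)$. So $(\chi_*,p_*)=(\chi,p)\circ\phi_1\circ\Psi$ is a normalized frame, and
$$
  y_*=y_t|_{t=1}\circ\Psi,\qquad G_*=G_1\circ\Psi .
$$
The required bounds follow from (\ref{speed}), from $|\Psi-\id|\lesssim e/\eps$ and from Cauchy estimates. \qed

{\it Proof of Theorem \ref{theo:kam}}. Starting from $(0,\chi_0,p_0)$, apply Lemma \ref{lem:step} with $\delta_k=2^{-k-1}\min(1,s_1-s_0)$, $k=0,1,\ldots$ The bounds for the defects are $e_0=O(\eps^2)$ and $e_{k+1}=C\delta_k^{-N}e_k^2/\eps$. The numbers $z_k=2^NC\delta_k^{-N}e_k/\eps$ satisfy $z_{k+1}=z_k^2$ and $z_0=O(\eps)$. Hence the increments of $(\chi,p,y)$ add up to $O(\eps)$, and those of $g$ to $O(\eps^2)$. For small $\eps$ all triples are therefore admissible and the lemma applies at every step. The frames converge in $C^2(U_{s_0})$, so their primitives converge as well. The limit is a normalized frame with zero defect. \qed

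\section{Suspension}
\label{sec:susp}

\subsection{The induction}

Fix $n$ and $r>1$. Put $R=\sqrt n\,r+n+1$ and $R_m=R-m$. Choose $M$ so large that on $U_R\subset\mC^2$
\begin{equation}
\label{arg}
  \re(1+a^2+b^2)\ge\tfrac12,\qquad |\arg(1+a^2+b^2)|\le\tfrac1{2n}.
\end{equation}
Let $\eta$ be the smallest of the constants of Lemma \ref{lem:abel} in dimensions $1,\ldots,n$. For a complex vector ${\bf x}$ we write ${\bf x}^2=\sum x_j^2$. Square roots are principal ones.

\begin{prop}
\label{prop:ind}
For each $m=0,\ldots,n$ there are a table $D\subset\mR^{m+1}$, a vector $\alpha\in\mR^m$ which is Diophantine with $\sigma=n+1$, a map $\Gamma=(X,F):B_{R_m}\to\mC^m\times\mC$ with $X$ odd and $F$ even, and a normalized frame $(\chi,P)$ on $U_{R_m}\subset\mC^{2m}$ (for $E=\id$) with the primitive $S$, such that the following holds.

{\bf (a)} $\Gamma$ embeds the real ball $B_{R_m}\cap\mR^m$ in the open upper half of $\partial D$.

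{\bf (b)} The function $\ell=2+S^+-S$ does not vanish, $|\arg\ell|\le m/n$, and
$$
  \ell^2=(\Gamma\circ\chi-I\Gamma\circ\chi^+)^2 .
$$

{\bf (c)} The Jacobians of $(\chi,P)$ and $(\chi,\chi^+)$ do not vanish, and $(\chi,P)$ is injective on $U_{R_m}\cap\mR^{2m}$.

{\bf (d)} $|\chi-a|\le\frac mn\eta|b|^2$ and $|W-1|\le\frac mn\eta$, where $\Phi=F\circ\chi$ and
$$
  W=\nu_m\Phi\Big(\frac{\Phi+\Phi^+}\ell+\frac{\Phi+\Phi^-}{\ell^-}\Big),\qquad
  \nu_m=\frac12\prod_{j=1}^m\sqrt{1+a_j^2+b_j^2}.
$$

{\bf (e)} $\displaystyle 2\int_{\Delta_r}\Big|\det\frac{\partial(\chi,P)}{\partial(a,b)}\Big|\,da\,db\ge(1-1/r)^m\meas\PP$.
\end{prop}

{\it Proof of Theorem \ref{theo:main}}. Let $\DD_+$ be the image of $\Delta_r$ under the map
\begin{equation}
\label{conjmap}
  \zeta\mapsto\big(\Gamma(\chi(\zeta)),\,I\Gamma(\chi^+(\zeta))\big)\in\PP .
\end{equation}
By {\bf (b)} the frame has zero defect for the Lagrangian $L=|\Gamma(v)-I\Gamma(v')|$ and $\ell_0=2$. So (\ref{EL}) holds. Its first equality expresses $P$ through $(\chi,\chi^+)$. Hence by {\bf (a)} and {\bf (c)} the map (\ref{conjmap}) is an analytic diffeomorphism onto an open set. The second equality is the law of reflection, so (\ref{conjmap}) conjugates $\rho_\alpha$ to $I\circ\beta$.

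Thus $\DD=\DD_+\cup I\DD_+$ is an isochronous island. The symplectic form pulls back to $\pm\sum dP_j\wedge d\chi_j$, so the left-hand side of {\bf (e)} equals $\meas\DD$. Take $m=n$ and $r$ such that $(1-1/r)^n>\thet$. Then shrink the polydisc until the ratio is exactly $\thet$. \qed

The rest of the section is the proof of Proposition \ref{prop:ind}. For $m=0$ we take $D=(-1,1)$, $F=1$ and $S=0$. Then $\ell=2$, $W=1$, the space $\PP$ consists of two points, and both sides of {\bf (e)} equal $2$.

Let $m\ge1$. We mark the objects in dimension $m-1$ by hats and write $v=(\hat v,v_m)$, $\zeta=(\hat\zeta,a_m,b_m)$. These objects are now fixed, and constants may depend on them. We apply Theorem \ref{theo:kam} in dimension $m$ with
$$
  s_0=R_m+\tfrac13,\quad s_1=R_m+\tfrac23,\quad
  \alpha=(\hat\alpha,2\eps),\quad \ell_0=2,\quad \nu=\nu_m .
$$

There are arbitrarily small $\eps$ for which {\bf (4)} holds with $\sigma=n+1$ and a fixed $c$. Indeed, for $k_m=0$ and small $\eps$ it follows from the condition on $\hat\alpha$. Each $k$ with $k_m\ne0$ excludes from an interval $[t,2t]$, $t\le1$, a set of measure at most $Cct|k|^{-n-1}$. For small $c$ the sum of these measures is less than $t$. Below $\eps$ takes only such values.

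\subsection{Approximate solution}

Put $x=\arctan v_m$ and $h=\cos x=(1+v_m^2)^{-1/2}$. We define
\begin{equation}
\label{mirror}
  \Gamma_g(v)=\Big(h\hat X(\hat v),\ \
  \frac x\eps+\frac\eps2\,h\sin x\;\hat\Gamma(\hat v)^2,\ \
  \big(1+g(v)\big)h\hat F(\hat v)\Big)
\end{equation}
and $L_g(v,v')=\sqrt{(\Gamma_g(v)-I\Gamma_g(v'))^2}$. The small term in the middle component is chosen to cancel the first order of the defect.

The initial frame is given by
\begin{gather*}
  (A,B)=\rho_{\eps\hat S(\hat\zeta)}(a_m,b_m),\qquad
  J=(1+a_m^2+b_m^2)^{-1/2}=(1+A^2+B^2)^{-1/2},\\
  \chi_0=(\hat\chi,A),\qquad p_0=\Big(J\hat P,\ \frac{JB}{1+A^2}\Big).
\end{gather*}
Here $\rho$ is a plane rotation through a small complex angle. Since $\hat S$ is even and $\hat S\circ\tau=-\hat S$, the maps $\chi_0,p_0$ have the symmetries of a frame, and
\begin{equation}
\label{A-a}
  A-a_m=O(\eps|b|^2).
\end{equation}
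From $\hat\ell=2+\hat S^+-\hat S$ and $\alpha_m=2\eps$ we get
\begin{equation}
\label{AB+}
  (A^+,B^+)=\rho_{\eps\hat\ell}(A,B).
\end{equation}

To find the primitive, consider on the $(A,B)$-plane the forms
$$
  \lambda=\frac{JB\,dA}{1+A^2},\qquad
  \lambda_0=\frac{J^2}{1+J}(B\,dA-A\,dB).
$$
Both have the differential $J^3dB\wedge dA$. Hence $\lambda=\lambda_0+d\Sigma$ on $U_R\subset\mC^2$, where $\Sigma$ is odd in $B$. The form $\lambda_0$ is invariant. Its value on the generator $B\partial_A-A\partial_B$ of rotations is $1-J$, and the value of $\lambda$ is $\frac1{J(1+A^2)}-J$. Therefore
\begin{equation}
\label{Sigma}
  (B\partial_A-A\partial_B)\Sigma=\frac1{J(1+A^2)}-1 .
\end{equation}
It also follows that $\lambda_0(A,B)=\lambda_0(a_m,b_m)+\eps(1-J)\,d\hat S$. Writing $\hat\mu=\hat P\cdot d\hat\chi=\langle\hat\mu\rangle+d\hat S$, we obtain
$$
  p_0\cdot E^{-1}d\chi_0=J\hat\mu+\eps^{-1}\lambda(A,B)
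  =J\langle\hat\mu\rangle+\eps^{-1}\lambda_0(a_m,b_m)+dS_0,
$$
where $S_0=\hat S+\eps^{-1}\Sigma(A,B)$. The first two terms on the right are invariant. So $(\chi_0,p_0)$ is a normalized frame with the primitive $S_0$.

\subsection{Assumptions of Theorem \ref{theo:kam}}

By (\ref{AB+}) the maps $\chi_0,p_0,y_0$ are holomorphic in $(\eps,\zeta)$ near $\{0\}\times\overline U_{s_1}$. At $\eps=0$
\begin{equation}
\label{limit}
  \chi_0=(\hat\chi,a_m),\qquad
  p_0=\Big(J\hat P,\frac{Jb_m}{1+a_m^2}\Big),\qquad
  y_0=(\hat\chi^+-\hat\chi,\ \hat\ell\,b_m).
\end{equation}
The Jacobi matrices of $(\chi_0,p_0)$ and $(\chi_0,y_0)$ at $\eps=0$ are block triangular. Since $\partial_{b_m}(Jb_m)=J^3(1+a_m^2)$, their determinants are
\begin{equation}
\label{dets}
  \pm J^{m+2}\det\frac{\partial(\hat\chi,\hat P)}{\partial\hat\zeta},\qquad
  \pm\hat\ell\,\det\frac{\partial(\hat\chi,\hat\chi^+)}{\partial\hat\zeta}.
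\end{equation}
They do not vanish, which proves {\bf (2)}.

After the substitution $v'=v+Ey$, the term $x/\eps$ of (\ref{mirror}) enters $L_g^2$ through the quotient $(\arctan(v_m+\eps y_m)-\arctan v_m)/\eps$. Hence $\Lambda^2$ is holomorphic in all its arguments and in $\eps$ near the compact set on which $\eps=g=g'=0$ and $(v,y)\in(\chi_0,y_0)(\overline U_{s_1})$. On this set
\begin{equation}
\label{Lambda0}
  \Lambda=\frac{\hat\ell}{J(1+a_m^2)}\ne0,\qquad
  |\arg\Lambda|\le\frac{m-1}n+\frac3{4n}<\frac\pi2
\end{equation}
by (\ref{arg}). So the principal root is holomorphic nearby. The symmetries are clear, and {\bf (1)} follows.

At $\eps=0$ we have $\Lambda_3=h^2\hat\Phi(\hat\Phi+\hat\Phi^+)/\Lambda=J\hat\Phi(\hat\Phi+\hat\Phi^+)/\hat\ell$, and likewise $\Lambda_4^-=J\hat\Phi(\hat\Phi+\hat\Phi^-)/\hat\ell^-$. Since $\nu_mJ=\nu_{m-1}$, we get
\begin{equation}
\label{w0}
  w_0=\hat W+O(\eps).
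\end{equation}
Now (\ref{A-a}), (\ref{w0}) and property {\bf (d)} in dimension $m-1$ give {\bf (3)}.

It remains to verify {\bf (5)}. Put $(A_t,B_t)=\rho_t(A,B)$, and let $(A_*,B_*)$ be the value at the midpoint $t=\eps\hat\ell/2$. By (\ref{AB+}) and (\ref{Sigma})
\begin{equation}
\label{action}
  2+S_0^+-S_0=\frac1{\eps J}\int_0^{\eps\hat\ell}\frac{dt}{1+A_t^2}
  =\frac{\hat\ell}{J(1+A_*^2)}+O(\eps^2).
\end{equation}
Now let $x=\arctan A$, $h=\cos x$ and $Q=(\hat\Gamma\circ\hat\chi)^2$. For $g=0$
\begin{align*}
  L_g(\chi_0,\chi_0^+)^2={}&hh^+\hat\ell^2+(h-h^+)(hQ-h^+Q^+)\\
  &+\Big(\frac{x^+-x}\eps+\frac\eps2\big(h^+Q^+\sin x^+-hQ\sin x\big)\Big)^2 .
\end{align*}
We have $x^+-x=O(\eps)$. Up to $O(\eps^2)$, the second term on the right equals $-(x^+-x)(Q^+-Q)h\sin x$, and the double product in the last square equals the same expression with the opposite sign. These terms cancel. Expansion at the midpoint gives
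$$
  hh^+=\frac1{1+A_*^2}+O(\eps^2),\qquad
  \frac{x^+-x}\eps=\frac{\hat\ell B_*}{1+A_*^2}+O(\eps^2).
$$
Since $1+A_*^2+B_*^2=J^{-2}$, we arrive at
$$
  L_g(\chi_0,\chi_0^+)^2=\frac{\hat\ell^2}{J^2(1+A_*^2)^2}+O(\eps^2).
$$
Taking the root with the help of (\ref{Lambda0}) and comparing with (\ref{action}), we obtain {\bf (5)}.
\medskip

Let $g$ and $(\chi,p)$ be given by Theorem \ref{theo:kam}. We put $\Gamma=\Gamma_g$ and $P=E^{-1}p$, and take $\eps$ small. Property {\bf (b)} follows from the vanishing of the defect and from (\ref{Lambda0}). Property {\bf (d)} follows from (\ref{taylor}), (\ref{A-a}) and the relation $W=(1+g\circ\chi)w=\hat W+O(\eps)$.

The Jacobians in {\bf (c)} do not vanish by (\ref{dets}). The limit map $(\chi_0,p_0)$ in (\ref{limit}) is injective at real points. Indeed, $Jb_m$ increases with $b_m$, so the last components determine $a_m,b_m$ and $J$, and then the others determine $\hat\zeta$. This map is therefore an embedding of the closed real ball of radius $R_m$, and so is its $C^1$-small perturbation $(\chi,p)$. This proves {\bf (c)}.

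\subsection{The table}

Let $\hat N$ be the Minkowski functional of $\hat D$. Consider the convex body
$$
  K=\big\{(\xi,x,z)\in\mR^{m-1}\times\mR\times\mR:\
  |x|\le\pi/2,\ \ \hat N(\xi,z)\le\cos x\big\}.
$$
For $|x|<\pi/2$ its boundary is smooth and positively curved. Indeed, the Hessian of $\hat N-\cos x$ is nonnegative there, and its kernel is spanned by the vector $(\xi,0,z)$, which is transversal to $\partial K$.

We round off the two tips of $K$ by convolution and gluing, as in \cite{Gho}. Let $\varphi$ be the square of the Minkowski functional of $K$. In the open cone over the smooth part of $\partial K$ it is smooth and has a positive definite Hessian. Let $\kappa$ be a cutoff function, even in all coordinates, with compact support in this cone and equal to $1$ near $Z=\partial K\cap\{|x|\le\arctan R\}$. Let $\varphi_1$ be the convolution of $\varphi$ with a narrow radial mollifier, plus a small positive multiple of $|\cdot|^2$. Then $\varphi_1\ge\varphi$, and $\varphi_1$ is as $C^2$-close to $\varphi$ on the support of $\kappa$ as we wish. So $\kappa\varphi+(1-\kappa)\varphi_1$ is smooth, with a positive definite Hessian everywhere. The set where it is less than $1$ is a table $K_0\subset K$ with $Z\subset\partial K_0$. It does not depend on $\eps$.

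The map $\Gamma^0=(h\hat X,x,h\hat F)$ embeds the real ball of radius $s_0$ in the upper half of $Z$. Let $\Gamma^\eps$ be the map (\ref{mirror}) with the middle component multiplied by $\eps$. Then $\Gamma^\eps-\Gamma^0=O(\eps^2)$ on $B_{s_0}$. Take a radial cutoff function $\kappa_1(v)$, equal to $1$ for $|v|\le R_m$ and to $0$ for $|v|\ge R_m+1/6$. In $\partial K_0$ replace the piece $\Gamma^0$ by $\Gamma^0+\kappa_1(\Gamma^\eps-\Gamma^0)$, and change the piece $I\Gamma^0$ symmetrically. This perturbation is $O(\eps^2)$ in $C^2$. So for small $\eps$ the new hypersurface bounds a table $K_\eps\subset(1+O(\eps))K$.

We define $D$ as the image of $K_\eps$ under the stretching $x\mapsto x/\eps$. It is a table, and {\bf (a)} holds.

\subsection{The measure}

Put $c_k=\int_{-\pi/2}^{\pi/2}\cos^kx\,dx$. Recall that $\omega_m=c_m\omega_{m-1}$ and $c_mc_{m-1}=2\pi/m$. After the stretching, the area element of $\partial K$ is $\cos^{m-1}x\,\sqrt{\eps^{-2}+O(1)}\,dx$ times the area element of $\partial\hat D$. The surface area of convex bodies is monotone under inclusion. Hence by (\ref{measP})
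$$
  \meas\PP\le\big(1+O(\eps)\big)\frac{\omega_mc_{m-1}}\eps|\partial\hat D|
  =\big(1+O(\eps)\big)\frac{2\pi}{m\eps}\meas\hat\PP .
$$
On the other hand,
$$
  \int_{a_m^2+b_m^2<r^2}J^{m+2}\,da_m\,db_m
  =\frac{2\pi}m\big(1-(1+r^2)^{-m/2}\big).
$$
By (\ref{dets}) and the relation $P=E^{-1}p$, the left-hand sides of {\bf (e)} in dimensions $m$ and $m-1$ satisfy
$$
  \meas\DD=\big(1-(1+r^2)^{-m/2}+O(\eps)\big)\frac{2\pi}{m\eps}\meas\hat\DD .
$$
Since $(1+r^2)^{-m/2}<1/r$, property {\bf (e)} holds for small $\eps$. Proposition \ref{prop:ind} is proved. \qed

{\bf Remark}. By {\bf (b)} the chord length on $\DD$ is cohomologous to the constant $2$. So the billiard flow over $\DD$ is conjugate, without a time change, to the suspension with the constant roof $2$, and it occupies the Liouville measure $2\meas\DD$. The total Liouville measure is the volume of $D$ times the area of the unit $m$-sphere. It equals $4$ for $m=0$, and at each step it is multiplied by at most $(1+O(\eps))c_mc_{m-1}/\eps$. Hence for the flow the ratio can also be made arbitrarily close to $1$.

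\section{Curves close to a circle}
\label{sec:circle}

{\it Proof of Theorem \ref{theo:circle}}. (1) We use Theorem \ref{theo:kam} with $n=M=1$, $s_0=5$, $s_1=R=6$, $\ell_0=0$, $\nu=-1/2$ and the rotation angle $\eps\in\EE$. Put
\begin{gather*}
  \Gamma_g(v)=\varrho(v)(\sin v,\cos v),\qquad
  \varrho(v)=1+\eps^2\big(v^2/8+g(v)\big),\\
  L_g(v,v')=\eps^{-2}\Big(2-\sqrt{(\Gamma_g(v)+\Gamma_g(v'))^2}\Big).
\end{gather*}
This Lagrangian describes the billiard between the curves $\Gamma_g$ and $-\Gamma_g$. For $v'=v+\eps y$ the expression under the root is
$$
  \big(\varrho(v)+\varrho(v')\big)^2-4\varrho(v)\varrho(v')\sin^2(\eps y/2).
$$
Hence on bounded sets
$$
  \Lambda=y^2/4-(v^2+v'^2)/8-g-g'+O(\eps^2).
$$
Take the frame $\chi_0=a$, $p_0=b/2$. Its primitive is $S_0=ab/(4\eps)$. In terms of $(a_*,b_*)=\rho_{\eps/2}(a,b)$ we have, up to $O(\eps^2)$,
$$
  y_0=b_*,\qquad a^2+(a^+)^2=2a_*^2,\qquad
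  S_0^+-S_0=(b_*^2-a_*^2)/4,\qquad w_0=1 .
$$
So assumptions {\bf (1)}--{\bf (5)} hold. We obtain $g=O(\eps^2)$ and a frame with zero defect. The equation $G(0)=0$ gives $\varrho(0)=1$.

For small real $\zeta$ the points $(-1)^k\Gamma_g(\chi(\rho_{k\eps}\zeta))$ form a billiard trajectory. Since $-\Gamma_g(v)=I\Gamma_g(-v)$ and $\chi$ is odd, they equal $I^k\Gamma_g(\chi(\rho_{k(\pi+\eps)}\zeta))$. Thus $I\circ\beta$ is locally conjugate to $\rho_{\pi+\eps}$, which $\tau$ conjugates to $\rho_{\pi-\eps}$. The formal series $f$ is determined by $\alpha$ and $f(0)$, see \cite{CdV,T13}. So $f$ is the Taylor series of the curve $\frac12I\Gamma_g$, written as a graph near $v=0$.
\medskip

(2) The function $X(v)=\frac12\varrho(v)\sin v$ has real critical points $\pm v_*$, where $v_*=\pi/2+O(\eps^2)$. The curve has vertical tangents there, and $x_*=X(v_*)$ has the stated expansion. On the disc $|v|\le4$ we have $1-X^2/x_*^2=\cos^2v+O(\eps^2)$. By Rouch\'e's theorem the only zeros of this function in the disc are the double zeros $\pm v_*$. So it has a holomorphic square root $\Omega$. We choose its sign so that $\Omega=\cos v+O(\eps^2)$ on the boundary circle, and hence in the disc.

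The equation $e^{i\phi}=\Omega+iX/x_*$ now defines a holomorphic function $\phi=v+O(\eps^2)$ with $X=x_*\sin\phi$. Its inverse is defined for $|\phi|<3$, and there $\varrho(v)\cos v=Y(\phi)=\cos\phi+O(\eps^2)$. We obtain
$$
  f(x)=-\tfrac12Y\big(\arcsin(x/x_*)\big).
$$
The principal branch of $\arcsin t$ is less than $3$ in modulus for $|t|<2$. Consequently $f$, as a function of $z=x^2/x_*^2$, is holomorphic in the slit disc $\{|z|<4\}\setminus[1,4)$. Near $z=1$ it is a holomorphic function of $\sqrt{1-z}=\cos\phi$ with the derivative $-\frac12+O(\eps^2)\ne0$ at zero. By Darboux's method \cite[Chapter VI]{FS}, the Taylor coefficients of such a function satisfy
$$
  f_{2j}x_*^{2j}=j^{-3/2}\big(c_0+c_1j^{-1}+O(j^{-2})\big),\qquad c_0\ne0 .
$$
This gives the radius of convergence and both asymptotic formulas.
\medskip

(3) If an embedded closed analytic curve contained the graph of $f$, then by analytic continuation it would contain the whole immersed arc $\frac12I\Gamma_g([-4,4])$. This arc passes through the same point at $v=\pi$ and at $v=-\pi$. The two tangent lines there are different, because $\varrho'(\pm\pi)=\pm\pi\eps^2/4+O(\eps^4)$. This is a contradiction. \qed

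\begin{thebibliography}{99}

\bibitem{AKN}
V.~I.~Arnold, V.~V.~Kozlov, A.~I.~Neishtadt,
Mathematical aspects of classical and celestial mechanics, 3rd ed., Springer, 2006.

\bibitem{BM}
M.~Bialy, A.~E.~Mironov,
The Birkhoff--Poritsky conjecture for centrally-symmetric billiard tables,
Ann. of Math. 196 (2022), 389--413.

\bibitem{CdV}
Y.~Colin de Verdi\`ere,
Sur les longueurs des trajectoires p\'eriodiques d'un billard,
S\'eminaire Sud-Rhodanien de G\'eom\'etrie III, Hermann, 1984, 122--139.

\bibitem{FS}
P.~Flajolet, R.~Sedgewick,
Analytic combinatorics, Cambridge University Press, 2009.

\bibitem{Gho}
M.~Ghomi,
The problem of optimal smoothing for convex functions,
Proc. Amer. Math. Soc. 130 (2002), 2255--2259.

\bibitem{KS}
V.~Kaloshin, A.~Sorrentino,
On the local Birkhoff conjecture for convex billiards,
Ann. of Math. 188 (2018), 315--380.

\bibitem{Kov}
I.~Koval,
Billiard tables with analytic Birkhoff normal form are generically Gevrey divergent,
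arXiv:2403.14448.

\bibitem{OAI}
OpenAI,
Rigidity of smooth billiards with a continuous caustic collar,
preprint, 2026, github.com/openai/math.

\bibitem{Rus}
H.~R\"ussmann,
\"Uber die Normalform analytischer Hamiltonscher Differentialgleichungen in der N\"ahe einer Gleichgewichtsl\"osung,
Math. Ann. 169 (1967), 55--72.

\bibitem{ST}
V.~Schastnyy, D.~Treschev,
On local integrability in billiard dynamics,
Exp. Math. 28 (2019), 362--368.

\bibitem{T13}
D.~Treschev,
Billiard map and rigid rotation,
Physica D 255 (2013), 31--34.

\bibitem{T15}
D.~Treschev,
On a conjugacy problem in billiard dynamics,
Trudy Mat. Inst. Steklova 289 (2015), 309--317.

\bibitem{T17}
D.~Treschev,
A locally integrable multi-dimensional billiard system,
Discrete Contin. Dyn. Syst. 37 (2017), 5271--5284.

\bibitem{WZ}
Q.~Wang, K.~Zhang,
Gevrey regularity for the formally linearizable billiard of Treschev,
Nonlinearity 38 (2025), 035030.

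\end{thebibliography}

\end{document}
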